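# A full large deviation principle for motion by curvature of zero temperature Ising droplets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a droplet evolving under the zero temperature Glauber dynamics of the Ising model on $\mathbb Z^2$. This is the case $\beta=\infty$ of the contour dynamics of Dagallier, who proved large deviation bounds for $\log 2<\beta<\infty$ and left the Ising case open. We prove a large deviation principle for non-degenerate droplets, uniformly in time for the Hausdorff distance, with the conjectured rate function $\iint (v-a\kappa)^2/2\mu$. The lower bound holds at every trajectory of finite cost, with no smoothness or uniqueness assumption. It is obtained from a magnetic field that reacts to the current shape of the droplet.

## 1 Introduction

When two phases coexist and the order parameter is not conserved, surface tension makes a droplet of one phase shrink. On the diffusive scale, the inward normal speed $v$ of its boundary is expected to be proportional to the curvature $\kappa$ [Li, Sp]:
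$$v=a\kappa. \tag{1.1}$$
A weak magnetic field $H$ adds a term $-\mu H$, where $\mu$ is the mobility. For the planar Ising model at zero temperature, the coefficients depend on the angle $\phi$ of the tangent through
$$a=\frac1{2(|\sin\phi|+|\cos\phi|)^2},\qquad \mu=\frac{|\sin\phi\cos\phi|}{|\sin\phi|+|\cos\phi|}. \tag{1.2}$$
Spohn [Sp] related pieces of this interface to exclusion and zero-range processes. Convergence of a whole droplet to (1.1) was proved by Lacoin, Simenhaus and Toninelli [LST1, LST2].

A droplet of size $N$ should follow a different trajectory with probability about $e^{-NI}$, where
$$I=\int_0^T\!\!\int_{\partial\Gamma_t}\frac{(v-a\kappa)^2}{2\mu}\,d\sigma\,dt \tag{1.3}$$
and $\sigma$ is arclength. Such functionals arise as sharp interface limits of mesoscopic actions, for the Allen–Cahn equation [KORV] and for Kac and Glauber+Kawasaki models [BBP, KT].

The closest work is that of Dagallier [D]. He adds to the Ising dynamics a growth move of rate $e^{-2\beta}$ at the four extremal segments of the droplet, called poles. The resulting contour dynamics is reversible. For $\log2<\beta<\infty$ he proves a large deviation upper bound, and a lower bound at those trajectories that are the *unique* weak solution of the equation with a *smooth* field [D, Theorems 2.17 and 2.19]. Uniqueness is an assumption there, and the Hausdorff distance is controlled only after integration in time. At $\beta=\infty$, formula (1.3) is obtained formally and the problem is stated as open.

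We settle the case $\beta=\infty$, and in this case we remove the restriction on the lower bound and obtain uniformity in time. As in [D], the droplets are bounded by four monotone arcs and stay away from degenerate shapes. We make no new claim at fixed finite $\beta$.

Two difficulties have to be overcome. First, the dynamics has no reversible measure of full support, so the Dirichlet form estimates of [D] are unavailable. We use martingale computations instead, within the weak convergence approach to large deviations [DE, BBuP].

Second, the mobility vanishes at the poles, where it is not a concave function of the slope. The usual smoothing of trajectories by convexity [KOV] therefore fails. For zero-range processes, Fehrman and Gess [FG] overcame a lack of convexity by proving uniqueness for the equation with a rough control. We take another route and steer the droplet with a feedback field, in the spirit of the penalisation of obstacle problems. The main new ingredient is an inequality that compares the mobilities of two nearly touching curves (Lemma 5.3).

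Section 2 presents the model and the results. Section 3 describes the limits of the process under changes of measure with entropy of order $N$. The upper and lower bounds are proved in Sections 4 and 5. Two estimates specific to the poles are postponed to Section 6, and auxiliary results to the appendices.

## 2 Model and results

### 2.1 Zero temperature Glauber dynamics

A *block* is a closed square of side $1/N$ with vertices in $(N^{-1}\mathbb Z)^2$. Each block carries a spin, and the droplet $\Gamma^N_t$ is the union of the minus blocks. We use the rates of [D, Section 2.1], with time accelerated by $N^2$:

- a block with two neighbours of each sign flips at rate $N^2/2$;
- a block with at least three neighbours of the opposite sign flips instantaneously;
- no other block flips.

The law of the process on $[0,T]$ is $\mathbb P^N$.

### 2.2 The state space

Let $\Omega$ be the set of non-empty compact connected subsets of $\mathbb R^2$ that meet every horizontal and vertical line in an interval, possibly empty. It carries the Hausdorff distance $d_{\mathcal H}$. The north, east, south and west *poles* of $\Gamma\in\Omega$, numbered $1$ to $4$, are the segments on which a coordinate is extremal. The extremal values are $z_1,\dots,z_4$.

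Put $\Gamma^{(1)}=\Gamma+(-\infty,0]^2$. Its boundary is a monotone curve $X^1=(x,y)$, which we parametrise by $u=x-y\in\mathbb R$. Then
$$\partial_uX^1=(1-\rho^1,-\rho^1),\qquad 0\le\rho^1\le1,$$
with $\rho^1=0$ near $-\infty$ and $\rho^1=1$ near $+\infty$. *Region 1* is $X^1(\mathbb R)\cap\Gamma$, the north-east arc of $\partial\Gamma$ including its two poles. Successive clockwise quarter turns of the coordinate frame define $\Gamma^{(k)},X^k,\rho^k$ and region $k$ for $k=2,3,4$.

**Definition 2.1.** The set $\mathcal U\subset\Omega$ of *non-degenerate* droplets is defined by two conditions.

1. Regions 1 and 3 are disjoint, and so are regions 2 and 4.
2. Region 1 has a point strictly to the right of the north pole and strictly above the east pole. The same holds for the other regions after rotation.

The set $\mathcal U$ is open in $\Omega$ and locally compact (Appendix B). It contains every element of $\Omega$ with a simple $C^1$ boundary, and every convex body with disjoint poles.

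Let $\Omega^N_{\rm mic}\subset\Omega$ consist of the unions of blocks with simple boundary whose poles have $p_k\ge2$ edges. **Initial condition:** we fix $\Gamma^{\rm ref}\in\mathcal U$ with simple boundary, and any $\Gamma_0^N\in\Omega^N_{\rm mic}$ converging to it in Hausdorff distance.

### 2.3 Results

Write $\chi(\rho)=\rho(1-\rho)$ and $\langle\Gamma,G\rangle=\int_\Gamma G$. By (1.2), on each region,
$$\tfrac12\partial_u\rho^k\,du=a\kappa\,d\sigma,\qquad \chi(\rho^k)\,du=\mu\,d\sigma .$$
A trajectory $\Gamma_\cdot$ in $\mathcal U$ has *finite energy* if
$$\sum_k\int_0^T\!\!\int_{\mathbb R}(\partial_u\rho^k)^2\,du\,dt<\infty. \tag{2.1}$$
Equivalently, $\partial\Gamma_t$ is a simple $C^1$ curve for almost every $t$, with curvature in $L^2(d\sigma\,dt)$.

Let $\Lambda^k$ be the image of $\chi(\rho^k)\,du\,dt$ under $(t,u)\mapsto(t,X^k_t(u))$, and $\Lambda=\sum_k\Lambda^k$. The $\Lambda^k$ are mutually singular, because two regions meet only along horizontal or vertical segments. A trajectory of finite energy is *driven by* $H\in L^2(\Lambda)$ if, for all $t$ and all $G\in C_c^\infty(\mathbb R^2)$,
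$$\langle\Gamma_t,G\rangle-\langle\Gamma_0,G\rangle=\sum_k\int_0^t\!\!\int_{\mathbb R}G(X^k)\Big[-\tfrac12\partial_u\rho^k+\chi(\rho^k)H(t',X^k)\Big]du\,dt'. \tag{2.2}$$
This is the weak form of $v=a\kappa-\mu H$, and it determines $H$.

**Definition 2.2.** If a trajectory in $\mathcal U$ is continuous, starts from $\Gamma^{\rm ref}$, has finite energy and is driven by some $H$, set
$$I(\Gamma_\cdot)=\frac12\int H^2\,d\Lambda=\int_0^T\!\!\int_{\partial\Gamma_t}\frac{(v-a\kappa)^2}{2\mu}\,d\sigma\,dt .$$
For any other trajectory in $\mathcal U$, set $I=+\infty$.

Càdlàg trajectories of compact sets are given the distance $d_T=\sup_{t\le T}d_{\mathcal H}$, the empty set being isolated. Sets of trajectories are always assumed measurable.

**Theorem 2.3.** *Let $T>0$ and let $\mathcal K\subset\mathcal U$ be compact.*

*(a) For every closed set $\mathcal F$ of $\mathcal K$-valued trajectories,*
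$$\limsup_{N\to\infty}\frac1N\log\mathbb P^N(\mathcal F)\le-\inf_{\mathcal F}I .$$

*(b) For every open set $\mathcal O$ of trajectories,*
$$\liminf_{N\to\infty}\frac1N\log\mathbb P^N(\mathcal O)\ge-\inf\{I(\Gamma_\cdot):\Gamma_\cdot\in\mathcal O\text{ takes values in }\mathcal U\}.$$

*(c) For each $A<\infty$, the $\mathcal K$-valued trajectories with $I\le A$ form a compact set.*

In particular, for every continuous trajectory $\bar\Gamma_\cdot$ in $\mathcal U$,
$$\lim_{\zeta\to0}\liminf_{N\to\infty}\frac1N\log\mathbb P^N\big(d_T(\Gamma^N_\cdot,\bar\Gamma_\cdot)\le\zeta\big)=-I(\bar\Gamma_\cdot),$$
and the same holds with $\limsup$. Here we use that the process cannot leave $\Omega$ from a compact subset of $\mathcal U$ when $N$ is large (Section 3.1).

**Remark 2.4.** The rate function of [D] is infinite unless the poles are points at almost every time. This condition does not survive at $\beta=\infty$. Holding a droplet still costs
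$$\frac T8\sum_k\int\frac{(\partial_u\rho^k)^2}{\chi(\rho^k)}\,du .$$
For a rectangle whose corners are rounded with the profile $\rho=\sin^2u$, $0\le u\le\pi/2$, this equals $\pi T$ although the poles are flat. For a disc it is infinite.

**Remark 2.5.** Condition 2 of Definition 2.1 is slightly stronger than the separation of consecutive poles assumed in [D]. It also excludes two poles joined by exactly two segments that form a re-entrant right angle. Unlike [D], we do not require the droplet to contain the origin. Pinching and extinction are covered neither there nor here.

### 2.4 Outline of the proof

The poles only retreat, so they are deleted $O(N)$ times in all. Each curve $X^k$ is therefore an exclusion process on the whole of $\mathbb Z$ with a source of bounded mass. This identifies the limits under any change of measure with entropy $O(N)$, and gives the upper bound.

For the lower bound, we surround the target trajectory by an outer and an inner barrier at distance of order $s$. Wherever the droplet crosses a barrier, a field proportional to the overlap pushes it back. We increase $s$ whenever the part of this field above a level $M$ reaches a small mass $c$. Because $c$ is small, dissipation and energy compensate for the possibility that the droplet has less mobility than the barrier. As a result $s$ stays of order $c$, and the cost of the field is controlled by that of the target.

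## 3 Change of measures

Fix a compact $\mathcal K\subset\mathcal U$ containing the initial conditions. In this section the process is stopped at $\tau_N=T\wedge\inf\{t:\Gamma^N_t\notin\mathcal K\}$.

### 3.1 Four exclusion processes

Take $N$ so large that opposite regions of droplets in $\mathcal K$ are more than ten blocks apart. Since $p_k\ge2$, no row or column then consists of a single block. The blocks that can flip are thus those at the corners of the boundary. We identify a corner with the centre $b$ of its block, and set $\epsilon_b=1$ if the flip adds the block and $\epsilon_b=-1$ otherwise.

A flip triggers a second one only in a pole with $p_k=2$. We call the two corners of such a pole *frozen*. The dynamics is then as follows: each non-frozen corner flips at rate $N^2/2$, and each pole with $p_k=2$ is deleted at rate $N^2$. Both moves lead to $\Omega^N_{\rm mic}$. There are $O(N)$ corners. Each deletion moves one $z_k$ inward by $1/N$, so there are at most $CN$ deletions.

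Let $\xi^k_i\in\{0,1\}$ be the value of $\rho^k$ on $(i/N,(i+1)/N)$. Every corner belongs to exactly one curve $X^k$, and its flip exchanges two neighbouring values of $\xi^k$. Deleting pole $k$ changes the leftmost $1$ of $\xi^k$ to $0$, and the rightmost $0$ of $\xi^{k-1}$ to $1$.

### 3.2 Cost of a change of measure

We use Girsanov's theorem for jump processes [J, Le]. If $\mathbb Q^N$ has finite entropy relative to $\mathbb P^N$, then under $\mathbb Q^N$ the rates of flips and deletions are multiplied by predictable factors $r_b$ and $r_k$. With $\ell(r)=r\log r-r+1$,
$$\frac1N{\rm Ent}(\mathbb Q^N|\mathbb P^N)=\mathbb E_{\mathbb Q^N}\mathcal C_N,\qquad \mathcal C_N=N\int_0^{\tau_N}\Big[\frac12\sum_b\ell(r_b)+\sum_k\mathbf 1_{p_k=2}\,\ell(r_k)\Big]dt. \tag{3.1}$$
By convention $r_b=1$ at frozen corners. Define measures on $[0,\tau_N]\times\mathbb R^2$ by
$$\Lambda^N=\frac1{2N}\sum_b\delta_b\,dt,\qquad F^N=\frac12\sum_b\epsilon_b(r_b-1)\,\delta_b\,dt,$$
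and let $\Lambda^{N,k},F^{N,k}$ be the contributions of $X^k$. Apply the inequality
$$\alpha(r-1)\le\ell(r)+e^\alpha-1-\alpha \tag{3.2}$$
with $\alpha=\pm A/N$. For $0<A\le N$ it gives
$$|F^N|([t,t']\times\mathbb R^2)\le\mathcal C_N/A+CA(t'-t). \tag{3.3}$$

Assume now that the entropy is $O(N)$. The expected number of deletions bounds $N^2\mathbb E\int\mathbf 1_{p_k=2}r_k\,dt$ by $CN$. Since $1\le C(r+\ell(r))$,
$$\mathbb E_{\mathbb Q^N}\int_0^{\tau_N}\mathbf 1_{p_k=2}\,dt\le C/N. \tag{3.4}$$
Let $\Phi$ be an observable whose increments $\Delta_b\Phi$ under flips are $O(N^{-2})$. Then
$$\Phi_t-\Phi_0=\int_0^t\Big[\partial_t\Phi+\frac{N^2}2\sum_br_b\,\Delta_b\Phi\Big]dt'+\sum_{\text{deletions up to }t}\Delta\Phi+o(1), \tag{3.5}$$
where the error tends to zero in probability, uniformly in $t\le\tau_N$. Indeed, the martingale of the flips has expected bracket $O(1/N)$, and the frozen corners included in the sum are negligible by (3.4).

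We apply (3.5) to countably many observables, taking test functions in countable dense families. We can therefore choose events $\mathcal T_N$, with $\mathbb Q^N(\mathcal T_N)\to1$, on which each of these errors tends to zero deterministically.

### 3.3 Limit trajectories

**Proposition 3.1.** *Any sequence of outcomes in $\mathcal T_N$ with bounded $\mathcal C_N$, indexed by infinitely many $N$, has a subsequence along which the following hold.*

1. *$\tau_N\to\tau$, and $\Gamma^N_\cdot$ converges for $d_T$ to a continuous $\mathcal K$-valued trajectory $\Gamma_\cdot$.*
2. *On $[0,\tau]$, this trajectory has finite energy and is driven by a field $H$ with $\frac12\int H^2d\Lambda\le\liminf\mathcal C_N$.*
3. *$\Lambda^N\to\Lambda$ and $F^N\to H\Lambda$ weakly, where $\Lambda$ is restricted to $[0,\tau]$.*

*Moreover, for $t\le\tau$, with $C=C(\mathcal K,T)$,*
$$\sum_k\int_0^t\!\!\int_{\mathbb R}(\partial_u\rho^k)^2\le C\Big(1+\int_{[0,t]\times\mathbb R^2}H^2d\Lambda\Big). \tag{3.6}$$

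The proof uses three lemmas, stated where they are needed and proved later.

*Proof.* We write formulas for $k=1$ and omit this index from $\xi$, $\rho$ and $X$.

**Step 1: convergence at fixed times.** Let $\langle\xi,\varphi\rangle=N^{-1}\sum_i\xi_i\varphi(i/N)$ for $\varphi\in C_c^\infty(\mathbb R)$. By (3.5),
$$\langle\xi_t-\xi_0,\varphi\rangle=\frac12\int_0^{t\wedge\tau_N}\langle\xi,\varphi''\rangle\,dt'+\int_{t'\le t}\varphi'(x-y)\,dF^{N,1}+\int_{t'\le t}\varphi\,d\nu^N+o(1). \tag{3.7}$$
Here $\nu^N$ has an atom of mass $\pm1/N$ for each deletion that affects $\xi$, so $|\nu^N|\le C$.

Extract a subsequence along which $\tau_N$, $\mathcal C_N$ and the measures $\nu^N,F^{N,k}$ converge. Up to $o(1)$, the right side of (3.7) has bounded variation in $t$, and the $z_k$ are monotone. By Helly's theorem we may assume that, for every $t$, the $z_k$ converge and the $\xi^k_t$ converge weakly. Then the curves $X^k_t$ converge, so $\Gamma^N_t\to\Gamma_t\in\mathcal K$ for every $t$ (Appendix B).

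**Step 2: the field.**

**Lemma 3.2 (Replacement).** *Along this subsequence, $\mathbf 1_{t<\tau_N}\xi_{\lfloor Nu\rfloor}\xi_{\lfloor Nu\rfloor+1}\to\mathbf 1_{t<\tau}\rho^2$ weakly-$*$ in $L^\infty(dt\,du)$.*

The weight of the vertex $i$ in $N\Lambda^{N,1}$ is $\frac12(\xi_{i-1}+\xi_i)-\xi_{i-1}\xi_i$. Hence $\Lambda^{N,k}\to\Lambda^k$. Let $F^k$ be the limit of $F^{N,k}$. For continuous functions $G^k$, inequality (3.2) with $\alpha=\epsilon_bG^k(t,b)/N$ gives
$$\sum_k\Big[\int G^kdF^k-\frac12\int(G^k)^2d\Lambda^k\Big]\le\lim\mathcal C_N .$$
By the Riesz representation theorem, $F^k=H\Lambda^k$ with $\frac12\int H^2d\Lambda\le\lim\mathcal C_N$.

**Step 3: the energy.** The limit of (3.7) is
$$\partial_t\rho=\tfrac12\partial_u^2\rho-\partial_u(\chi(\rho)H)+\nu, \tag{3.8}$$
in the sense of distributions on $(0,\tau)\times\mathbb R$, with $|\nu|\le C$.

**Lemma 3.3 (Energy estimate).** *Let $t\le T$, let $J$ be an open interval and $J'\subset J$ a compact one. If $\rho$ takes values in $[0,1]$ and solves (3.8) on $(0,t)\times J$, then for $0<\varepsilon\le1$,*
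$$\int_0^t\!\!\int_{J'}\frac{(\partial_u\rho)^2}{\chi(\rho)+\varepsilon}\le C(J,J',T)\Big(1+\int_0^t\!\!\int_J\chi(\rho)H^2+\frac{|\nu|}\varepsilon\Big).$$

As $\partial_u\rho$ vanishes outside a fixed bounded interval, the case $\varepsilon=1$ proves (3.6).

**Step 4: the equation.** Apply (3.5) to $\langle\Gamma,G\rangle$. Deletions contribute $O(1/N)$ in total. A corner at the vertex $i$ has sign $\xi_{i-1}-\xi_i$ and centre $b_i=\frac12\big(X(\frac{i-1}N)+X(\frac{i+1}N)\big)$. With $\hat\xi_i=\frac12(\xi_{i-1}+\xi_{i+1})$, summation by parts gives
$$\frac12\sum_i(\xi_{i-1}-\xi_i)G(b_i)=\frac1{2N}\sum_i\xi_i\,\nabla G(b_i)\cdot(1-\hat\xi_i,-\hat\xi_i)+O(1/N).$$
By Lemma 3.2, the time integral of this expression converges to that of
$$\frac12\int\rho\,\partial_u[G(X)]\,du=-\frac12\int G(X)\,\partial_u\rho\,du .$$
The remaining term in (3.5) is $\int G\,dF^N+o(1)$, and no mass of $F^N$ concentrates at a fixed time by (3.3). This proves (2.2) for all $t\le T$, with the integral stopped at $\tau$.

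**Step 5: uniform convergence.**

**Lemma 3.4.** *The functions $t\mapsto z_k(\Gamma_t)$ are continuous on $[0,T]$.*

Monotone functions that converge to a continuous limit do so uniformly. Hence $|\nu^N|$ is asymptotically small on short time intervals. By (3.3) and (3.7), the functions $\langle\xi^k_t,\varphi\rangle$ are asymptotically equicontinuous. The curves $X^k_t$ therefore converge uniformly in time to continuous limits, and so do the droplets. ∎

## 4 Large deviation upper bound and properties of the rate function

**Lemma 4.1.** *Let $B_N$ be sets of $\mathcal K$-valued trajectories with $\mathbb P^N(B_N)\ge e^{-N(A+o(1))}$ along a sequence of values of $N$. Along a subsequence, there are elements of $B_N$ that converge for $d_T$ to a trajectory with $I\le A$.*

*Proof.* Take $\mathbb Q^N=\mathbb P^N(\cdot\,|B_N)$. By (3.1), $\mathbb E_{\mathbb Q^N}\mathcal C_N\le A+o(1)$. For each $A'>A$, Markov's inequality shows that $B_N\cap\mathcal T_N\cap\{\mathcal C_N\le A'\}$ is non-empty for large $N$. Choose outcomes in $B_N\cap\mathcal T_N$ with $\limsup\mathcal C_N\le A$, and apply Proposition 3.1. ∎

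Taking $B_N=\mathcal F$ proves Theorem 2.3(a).

Part (c) follows from part (b), whose proof does not use it. Let $\Gamma^n_\cdot$ be $\mathcal K$-valued with $I\le A$. By (b), there is an increasing sequence $N_n$ such that the ball of radius $1/n$ around $\Gamma^n_\cdot$ has $\mathbb P^{N_n}$-probability at least $e^{-N_n(A+1/n)}$. Apply Lemma 4.1 in a compact neighbourhood of $\mathcal K$. It gives a subsequence of $(\Gamma^n_\cdot)$ converging to a trajectory with $I\le A$.

## 5 Lower bound large deviations

We first work near a fixed $\Gamma^*\in\mathcal U$. Let $\mathcal K$ be the closed ball of small radius $\eta$ around $\Gamma^*$ in $\Omega$. The target $\bar\Gamma_\cdot$ has finite cost and stays within distance $\eta/2$ of $\Gamma^*$. All objects attached to it carry a bar. Constants $C$ depend only on $T$ and on the charts defined next.

### 5.1 Charts and barriers

As in [Sp, LST1], we describe the curve by column heights near the poles and by diagonal heights elsewhere. Constructions are given for the north pole and region 1, and are repeated by rotation.

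Let $[x_0',x_0]$ be the set of abscissas of the north pole of $\Gamma^*$, and $y_0$ the largest ordinate of its east pole. Choose $\delta>0$ so that region 1 has a point with $x\ge x_0+10\delta$ and $y\ge y_0+10\delta$, and likewise for the other regions. For $0<n<10$ define the intervals
$$Z(n)=[x_0'-n\delta,\,x_0+n\delta],\qquad U(n)=\{u:X^{1}(u)\in[x_0+n\delta,\infty)\times[y_0+n\delta,\infty)\},$$
where $X^1$ is the curve of $\Gamma^*$. A chart consists of a coordinate $\pi$, an interval $J$, a smaller interval called its core, and a height function $g$:

| chart | $\pi(x,y)$ | $J$ | core | height of $\Gamma$ |
|---|---|---|---|---|
| polar | $x$ | $Z(7)$ | $Z(6)$ | $\max\{y:(x,y)\in\Gamma\}$ |
| diagonal | $x-y$ | $U(4)$ | $U(5)$ | $(x+y)/2$ at $X^1(u)$ |

This gives eight charts, indexed by $j$. Choose a smooth $\psi_j:\mathbb R\to[0,1]$, supported in $J_j$ and equal to $1$ on the core. Choose also $\omega_j\in C_c^\infty(\mathbb R^2,[0,1])$, equal to $1$ near the arc of $\partial\Gamma^*$ described by the chart and to $0$ near the rest of $\partial\Gamma^*\cap\pi_j^{-1}(J_j)$.

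If $\eta$ is small, droplets $\Gamma,\Gamma'$ within $2\eta$ of $\Gamma^*$ have their north pole above $Z(1)$ and satisfy (Appendix B)
$$\max_j\int_{J_j}(g_j-g_j')_+\le|\Gamma\setminus\Gamma'|\le\sum_j\int_{{\rm core}_j}(g_j-g'_j)_+ . \tag{5.1}$$

Consider a trajectory in $\mathcal K$ driven by $H$. Testing (2.2) against $\omega_j\,\varphi\circ\pi_j$ gives, in each chart,
$$\partial_tg=\partial\theta+mH, \tag{5.2}$$
where $\partial$ is the derivative in the chart coordinate, $H$ is evaluated on the graph, and
$$\theta=-\frac\rho2,\quad m=\chi(\rho)\quad\text{(diagonal)},\qquad \theta=\frac{\partial g}{2(1+|\partial g|)},\quad m=2|\theta|\quad\text{(polar)}.$$
In the chart, $\Lambda$ has density $m$. The same statements hold on the larger intervals $Z(8)$ and $U(1/2)$.

In a polar chart $g$ is only of bounded variation, since the curve may have vertical parts. On region 1 we have $\theta=-\rho/2$ and $dx=(1-\rho)du$. As $\partial_u\rho=0$ almost everywhere on $\{\rho=1\}$, the function $\theta$ is absolutely continuous in $x$. Thus all terms of (5.2) are integrable in space and time. The singular part of the measure $Dg$ is carried by $\{|\theta|=1/2\}$ and has the sign of $\theta$.

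Consequently, in either type of chart, two curves with square integrable curvature satisfy
$$(\theta-\theta')\,D(g-g')\ge0,\qquad|\partial(g-g')|\ge2|\theta-\theta'|,\qquad|m-m'|\le2|\theta-\theta'|. \tag{5.3}$$
Primes here denote the second curve. The first inequality is between measures, and the others hold almost everywhere.

With $0/0=0$, and with $U^k(n)$ the analogue of $U(n)$ for region $k$, put
$$\mathcal E(\Gamma)=1+\sum_k\int_{\mathbb R}(\partial_u\rho^k)^2+\sum_k\int_{U^k(1)}\frac{(\partial_u\rho^k)^2}{\chi(\rho^k)} .$$
Differentiating (5.2) on $U(1/2)$ gives (3.8) with $\nu=0$. Letting $\varepsilon\to0$ in Lemma 3.3, we find that $\int_0^T\mathcal E(\bar\Gamma_t)\,dt<\infty$. With (3.6), we also find that the limits in Proposition 3.1 satisfy
$$\int_0^t\mathcal E(\Gamma_{t'})\,dt'\le C\Big(1+\int_{[0,t]\times\mathbb R^2}H^2d\Lambda\Big),\qquad t\le\tau. \tag{5.4}$$
The change of variables $dx=(1-\rho)du$ shows that, in a polar chart,
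$$\int_{Z(8)\setminus Z(2)}\frac{(\partial\theta)^2}m+\int_{Z(2)}\big(\partial(m\wedge\tfrac34)\big)^2\le C\mathcal E(\Gamma). \tag{5.5}$$
In a diagonal chart, the bound on $\int(\partial\theta)^2/m$ holds on all of $J$.

We now define the barriers. Let $A:\mathbb R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,2\delta]$ and to $1$ on $[3\delta,\infty)$. Move region 1 of $\bar\Gamma_t$ by the map
$$(x,y)\mapsto\big(x+sA(x-x_0),\ y+sA(y-y_0)\big),$$
and move the other regions in the same way. These maps preserve monotone curves, and adjacent maps agree on the common pole. For $|s|\le s_0$ with $s_0$ small, the four images bound a droplet $\bar\Gamma^s_t$ within $2\eta$ of $\Gamma^*$. It increases with $s$, and $|\bar\Gamma^s_t\setminus\bar\Gamma^{-s}_t|\le Cs$ for $s\ge0$.

In each chart, the height of the barrier is given by
$$\bar g^s\circ\phi_s=\bar g+s .$$
In a diagonal chart $\phi_s$ is the identity. In a polar chart $\phi_s(x)=x+s\tilde A(x)$, with $\tilde A(x)=A(x-x_0)-A(x_0'-x)$.

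**Lemma 5.1.** *For $s<s'$ we have $\bar g^{s'}\ge\bar g^s+s'-s$. The barrier solves (5.2) on $J$ with a field $\bar H^s$ such that*
$$\bar m^s\circ\phi_s\le2\bar m,\qquad|\bar H^s\circ\phi_s-\bar H|\le|s|R\ \text{ on }\{\bar m>0\},\qquad\iint\bar mR^2<\infty,$$
*where $R$ does not depend on $s$. It satisfies the bounds (5.5) on $J$, with right side $C\mathcal E(\bar\Gamma_t)$.*

*Proof.* Only polar charts need an argument. As $s$ increases, $\phi_s^{-1}(x)$ moves towards the pole without crossing it, which gives the first claim. On $Z(2)$ the barrier is a vertical translate of the target. Elsewhere $\bar\theta=\pm\bar m/2$, with a fixed sign on each side, and
$$\bar m^s\circ\phi_s=\frac{\bar m}{1+s(1-\bar m)\,\partial\tilde A} .$$
Hence $(\partial\bar\theta^s)\circ\phi_s=\partial\bar\theta+O(s)(|\partial\bar\theta|+\bar m)$, while $(\partial_t\bar g^s)\circ\phi_s=\partial_t\bar g$. The claims follow from (5.5), with $R=C\big(1+|\bar H|+\mathbf 1_{Z(2)^c}|\partial\bar\theta|/\bar m\big)$. ∎

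### 5.2 The feedback field

Fix a smooth compactly supported $H_0$ on $[0,T]\times\mathbb R^2$, and parameters $0<c<1$ and $M,\lambda>1$. Given $t$, $\Gamma$ and $s\in[0,s_0]$, define for each chart and each sign
$$w_j^\pm=\pm\big(g_j-\bar g_j^{\pm s}(t)\big),\qquad f_j^\pm=\lambda\psi_j\,(w_j^\pm)_+,\qquad q_j^\pm=(f_j^\pm-M)_+ .$$
The total excess $\Sigma(t,\Gamma,s)=\sum_{j,\pm}\int q_j^\pm$ is continuous. It is non-increasing in $s$, strictly so while it is positive. Therefore
$$s^*(t,\Gamma)=s_0\wedge\inf\{s\in[0,s_0]:\Sigma(t,\Gamma,s)\le c\}$$
is continuous. Along a trajectory we use the value $s(t)=\sup_{t'\le t}s^*(t',\Gamma_{t'})$, and set
$$H_1(t,X)=\sum_j\omega_j(X)\,(f_j^--f_j^+)(\pi_jX). \tag{5.6}$$
For fixed parameters, this field is bounded and depends only on the past of the trajectory.

**Proposition 5.2.** *For every small $c$, one can choose $M$ and $\lambda$ with the following property. Let $(\Gamma_t)_{t\le\tau}$ be a continuous trajectory in $\mathcal K$ that starts from $\bar\Gamma_0$, satisfies (5.4) and is driven by $H_0+H_1$. Then*
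$$\sup_{t\le\tau}|\Gamma_t\,\triangle\,\bar\Gamma_t|\le o_c(1),\qquad\int H_1^2\,d\Lambda\le C\int(\bar H-H_0)^2d\bar\Lambda+o_c(1).$$
*The term $o_c(1)$ tends to zero with $c$, uniformly over these trajectories. The constant $C$ does not depend on $H_0$.*

For a given chart and sign we omit the indices. From now on $\bar\theta^s,\bar m^s,\bar H^s$ refer to the barrier of that sign, with parameter $\pm s$. Set $\vartheta=\pm(\theta-\bar\theta^s)$ and $\mathcal E=\mathcal E(\Gamma_t)+\mathcal E(\bar\Gamma_t)$. The following lemma is proved in Section 6.2.

**Lemma 5.3 (Comparison of mobilities).** *There is $C_0$, depending only on the charts, such that $\int q\le c$ implies*
$$\int(\bar m^s+|\vartheta|)\,q^2\le C_0\Big(\int mq^2+c\int|\vartheta|\,|Dq|+c^2\mathcal E\Big).$$

*Proof of Proposition 5.2.* Constants $C'$ may also depend on $\bar\Gamma_\cdot$ and $H_0$, and constants $C_M$ may in addition depend on $M$. Neither depends on $c$ or $\lambda$.

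The function $s(\cdot)$ is continuous and non-decreasing, and $s(0)=0$. We work up to $\tau'=\tau\wedge\inf\{t:s(t)=s_0\}$. Before that time $\Sigma\le c$, with equality $ds$-almost everywhere. On each core $\lambda w_+\le M+q$, so (5.1) gives
$$\lambda|\Gamma_t\setminus\bar\Gamma_t^{s}|+\lambda|\bar\Gamma_t^{-s}\setminus\Gamma_t|\le CM,\qquad\lambda\int_Jw_+\le CM. \tag{5.7}$$

**Step 1: a differential inequality.** For $\alpha\in\{0,M\}$, let $f_\alpha=(f-\alpha)_+$, so that $f_0=f$ and $f_M=q$. Define
$$V_\alpha=\int_{\psi>0}\frac{f_\alpha^2}{2\lambda\psi},\qquad\mathcal D_\alpha=\int|\vartheta|\,|Df_\alpha|,\qquad\mathcal G=\mathcal D_0+\int mf^2,\qquad E=\lambda\int|\vartheta|\,(\psi+|\partial\psi|)\,w_+ .$$
These quantities are bounded for fixed parameters, and $\mathcal D_M\le\mathcal D_0$.

The integrand of $V_\alpha$ is convex in $w$, with derivative $f_\alpha$. At fixed $s$, the map $t\mapsto w$ is absolutely continuous in $L^1$, and its derivative depends continuously on $s$ in $L^1$. By Lemma 5.1, increasing $s$ decreases $w$ by at least the same amount. Varying $t$ and $s$ in turn along fine partitions therefore gives
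$$dV_\alpha+\Big(\int f_\alpha\Big)ds\le\Big(\int f_\alpha\big[\partial\vartheta\pm\big(m(H_0+H_1)-\bar m^s\bar H^s\big)\big]\Big)dt .$$
We bound three contributions to the right side.

- By the chain rule for functions of bounded variation [AFP, Theorem 3.99], $Df_\alpha$ equals $\lambda\psi\,Dw+\lambda w\,\partial\psi$ times a density with values in $[0,1]$. This density vanishes Lebesgue-almost everywhere on $\{w\le0\}$. Since $\vartheta\,Dw\ge0$ by (5.3),
$$\int f_\alpha\,\partial\vartheta=-\int\vartheta\,Df_\alpha\le-\mathcal D_\alpha+2E.$$
- Where some $f_j^+$ is positive, the curve is outside $\bar\Gamma^s_t$. Where some $f_j^-$ is positive, it is inside $\bar\Gamma^{-s}_t$. These cases exclude each other, so $\pm H_1\le-f$ almost everywhere on $\{f>0,\,m>0\}$.
- Put $e=|H_0-\bar H^s|$, with $H_0$ evaluated on the graph of $g$. By (5.3), $|mH_0-\bar m^s\bar H^s|\le2\|H_0\|_\infty|\vartheta|+\bar m^se$.

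As $\int|\vartheta|f\le E$, we obtain
$$dV_\alpha+\Big(\int f_\alpha\Big)ds+\Big(\mathcal D_\alpha+\int mff_\alpha\Big)dt\le\Big(C'E+\int\bar m^sf_\alpha e\Big)dt. \tag{5.8}$$

**Step 2: the case $\alpha=M$.** We have $fq=q^2+Mq$ and $\int mq\ge\int\bar m^sq-2E$. By Young's inequality and Lemma 5.3,
$$\int\bar m^sq\,(e-M)\le\int mq^2+c\,\mathcal D_M+c^2\mathcal E+C_0\int\bar m^s(e-M)_+^2 .$$
Thus (5.8) becomes
$$dV_M+\Big(\int q\Big)ds\le\Big(C_ME+c^2\mathcal E+C_0\int\bar m^s(e-M)_+^2\Big)dt. \tag{5.9}$$

**Step 3: the case $\alpha=0$.** Write $f=q+f\wedge M$. By (5.3), $\int\bar m^s(f\wedge M)^2\le\int mf^2+2ME$. With $C_1=2C_0+2$, Lemma 5.3 gives
$$\int\bar m^sf^2\le C_1(\mathcal G+c^2\mathcal E)+4ME .$$
Using $fe\le f^2/(2C_1)+C_1e^2$ in (5.8), we find
$$dV_0+\tfrac12\mathcal G\,dt\le\Big(C_ME+c^2\mathcal E+C_1\int\bar m^se^2\Big)dt. \tag{5.10}$$

**Step 4: the term $E$ is small for large $\lambda$.** Let $0<\varepsilon<1$. Since $|\partial\psi|\le C\sqrt\psi$, the set $\{\psi\le\varepsilon^2\}$ contributes at most $C_M\varepsilon$ to $E$, by (5.7). On $S=\{\psi>\varepsilon^2,\ w>0\}$, Hölder's inequality bounds the contribution by
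$$C\varepsilon^{-2}\int_S|\vartheta|f\le C\varepsilon^{-2}\Big(\int|\vartheta|f^2\Big)^{1/2}\Big(\int_S\vartheta^2\Big)^{1/4}.$$
Lemma 5.3 and $f\le q+M$ give $\int|\vartheta|f^2\le C_M(\mathcal G+\mathcal E)$. By (5.3) and (5.7),
$$2\lambda\varepsilon^2\int_S\vartheta^2\le\mathcal D_0+E\le\mathcal G+C_M .$$
Since $\mathcal E\ge1$, it follows that $E\le C_M(\varepsilon+\varepsilon^{-5/2}\lambda^{-1/4})(\mathcal G+\mathcal E)$. Given $c$ and $M$, we can therefore choose $\lambda\ge M/c$ so large that the terms $C_ME$ in (5.9) and (5.10) are at most $c^2(\mathcal G+\mathcal E)$.

**Step 5: conclusion.** Let $R_1=\|H_0\|_\infty+|\bar H|+s_0R$. By Lemma 5.1, whatever the function $s(\cdot)$,
$$\iint\bar m^se^2\le C\iint\bar mR_1^2\le C',\qquad\iint\bar m^s(e-M)_+^2\le C\iint\bar m\,(R_1-M)_+^2 .$$
Choose $M$ so that the last quantity is at most $c^2$ in every chart. Then choose $\lambda$ as in Step 4.

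Let $Y=\sum_{j,\pm}\int_0^{\tau'}\mathcal G\,dt$. Up to time $\tau'$ we have $\int H_1^2d\Lambda\le CY$, so (5.4) gives $\int_0^{\tau'}\mathcal E\,dt\le C'+CY$. Integrate (5.10), using $V_0\ge0$ and $V_0(0)=0$. For small $c$ the terms $c^2Y$ are absorbed, and
$$Y\le C'c^2+C\sum_{j,\pm}\iint\bar m^se^2\le C'. \tag{5.11}$$
Next sum (5.9) over charts and signs, and integrate. Since $\Sigma=c$ holds $ds$-almost everywhere, we get $c\,s(\tau')\le C'c^2$. For small $c$, this shows that $s(\tau')\le C'c<s_0$, hence $\tau'=\tau$. By (5.7), $|\Gamma_t\,\triangle\,\bar\Gamma_t|\le C'c$ for all $t\le\tau$.

Finally, Lemma 5.1 and the smoothness of $H_0$ give
$$e\circ\phi_{\pm s}\le|\bar H-H_0|+sR+C'\big(s+|g\circ\phi_{\pm s}-\bar g|\big),$$
where the first term on the right is evaluated on the target curve. The function $g\circ\phi_{\pm s}-\bar g$ is bounded, and its $L^1$ norm is at most $C'c$ by (5.1). Therefore
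$$\iint\bar m^se^2\le C\int(\bar H-H_0)^2d\bar\Lambda+C'c,$$
and (5.11) completes the proof. ∎

### 5.3 The microscopic lower bound

Let $H_1^N$ be the field (5.6) computed from the past of the stopped microscopic process, with each $f_j^\pm$ averaged over the interval of length $1/N$ centred at $\pi_jb$. Put $H^N=H_0+H_1^N$, and define $\mathbb Q^N$ by
$$r_b=\exp\big(\epsilon_bH^N(t,b)/N\big)\ \text{ at non-frozen corners},\qquad r_k=1 .$$
For fixed parameters, Taylor expansion gives
$$\mathcal C_N=\frac12\int(H^N)^2d\Lambda^N+O(1/N),\qquad F^N=H^N\Lambda^N+O(1/N), \tag{5.12}$$
the second in total variation. In particular $\mathcal C_N$ is bounded.

Consider a convergent sequence of outcomes given by Proposition 3.1. By continuity of $s^*$, the functions $s(\cdot)$ converge uniformly. Hence the $f_j^\pm$ converge in $L^1([0,T]\times J_j)$ and remain bounded.

The arc of chart $j$ has at most two corners for each value of $\pi_j$. So an error in $f_j^\pm$ that is small in $L^1$ gives, after averaging, an error that is small in $L^1(\omega_j\Lambda^N)$. The same holds for $\Lambda$, because $m\le1$. Approximating the limits of the $f_j^\pm$ by continuous functions, we conclude that
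$$H^N\Lambda^N\to(H_0+H_1)\Lambda,\qquad\int(H_1^N)^2d\Lambda^N\to\int H_1^2\,d\Lambda .$$
Every limit is thus driven by $H_0+H_1$, and Proposition 5.2 applies to it. Its two bounds therefore hold for the microscopic process, up to an arbitrarily small error, with probability tending to one.

Now let $c=c_N$ tend to zero, with $M$ and $\lambda$ chosen accordingly. If this is done slowly enough, the errors in (5.12) still vanish, $\sup_{t\le\tau_N}|\Gamma^N_t\,\triangle\,\bar\Gamma_t|\to0$ in probability, and
$$\limsup_N\mathbb E_{\mathbb Q^N}\int(H_1^N)^2d\Lambda^N\le C\|\bar H-H_0\|^2_{L^2(\bar\Lambda)} .$$
The entropy is still $O(N)$, so $\mathcal C_N$ is tight and Proposition 3.1 applies to this new sequence.

Every limit has $|\Gamma_t\,\triangle\,\bar\Gamma_t|=0$ on $[0,\tau]$. Both trajectories are continuous, start from the same droplet, and have simple boundaries at almost every time. They therefore coincide on $[0,\tau]$. As the target stays within $\eta/2$ of $\Gamma^*$, uniform convergence forces $\tau_N=T$ for large $N$. Consequently, in $\mathbb Q^N$-probability,
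$$d_T(\Gamma^N_\cdot,\bar\Gamma_\cdot)\to0,\qquad\int H_0^2\,d\Lambda^N\to\int H_0^2\,d\bar\Lambda .$$
The last integrals are bounded. By (3.1), (5.12) and the triangle inequality in $L^2$,
$$\limsup_N\frac1N{\rm Ent}(\mathbb Q^N|\mathbb P^N)\le\frac12\Big(\|H_0\|_{L^2(\bar\Lambda)}+C\|\bar H-H_0\|_{L^2(\bar\Lambda)}\Big)^2 .$$
Apply the entropy inequality $\log\mathbb P(B)\ge-({\rm Ent}(\mathbb Q|\mathbb P)+\log2)/\mathbb Q(B)$, and then let $H_0\to\bar H$ in $L^2(\bar\Lambda)$. For every $\zeta>0$ this gives
$$\liminf_N\frac1N\log\mathbb P^N\big(d_T(\Gamma^N_\cdot,\bar\Gamma_\cdot)<\zeta\big)\ge-I(\bar\Gamma_\cdot). \tag{5.13}$$

### 5.4 Extension to later times

Let $\bar\Gamma_\cdot$ be any trajectory in $\mathcal U$ of finite cost. Its range is compact. We can thus choose $0=t_0<\dots<t_n=T$ so that (5.13) applies on each $[t_i,t_{i+1}]$, with the $t_i$, $i<n$, taken among the times at which the boundary is simple.

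Since (5.13) holds for every $\zeta$, it holds on $[0,t_1]$ for some sequence $\zeta_N\to0$. It also holds on $[t_1,t_2]$ for *every* sequence of initial conditions converging to $\bar\Gamma_{t_1}$. In particular it holds for the least favourable ones within distance $\zeta_N$. The Markov property and the additivity of $I$ give (5.13) on $[0,t_2]$, and by induction on $[0,T]$. This proves Theorem 2.3(b). ∎

## 6 Behaviour of the poles

### 6.1 The height of a pole cannot jump

A jump would require a protrusion whose width tends to zero. We show that the curvature at its tip would then violate (2.1).

*Proof of Lemma 3.4.* Consider $z(t)=z_1(\Gamma_t)$, with $z(0-)=z(0)$ and $z(T+)=z(T)$. Suppose that $z(t_0-)>z(t_0+)$, so that $t_0\le\tau$. By Step 4 of Proposition 3.1, each $\langle\Gamma_t,G\rangle$ is continuous on $[0,T]$. Hence $\Gamma_{t_0}$ has no area above height $z(t_0+)$. As $\Gamma^{\rm ref}$ is the closure of its interior, $t_0>0$.

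Choose $z(t_0+)<y_1<y_2<y_3<z(t_0-)$. On $\mathcal K$, the north pole is uniformly higher than the east and west poles. We can therefore take $y_1$ so that only regions 4 and 1 reach height $y_1$ when $t<t_0$ is close to $t_0$.

Let $W_t(y)$ be the width of $\Gamma_t$ at height $y$. For $y\ge y_1$, it equals the $|dx|$-measure of the part of the boundary at heights at least $y$, so it is non-increasing in $y$. Let $G=G(y)$ be smooth, positive on $(y_1,y_3)$, zero elsewhere and non-decreasing on $[y_1,y_2]$. Put $P(t)=\int GW_t\,dy$. Then
$$P(t_0)=0,\qquad W_t(y_2)\le CP(t).$$

On region 1, integration by parts gives
$$-\frac12\int G\,\partial_u\rho\,du=\frac12\int G'(y)\,\chi(\rho)\,du,$$
and region 4 is symmetric. We have $\chi\,du\le|dx|$, and $G'\ge0$ below $y_2$. So the curvature term in (2.2) is at least $-CW_t(y_2)$. Moreover
$$\sum_k\int G^2\chi\,du\le\int G^2|dx|=\int(G^2)'\,W_t\,dy\le CP(t).$$
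With $h(t)^2=\sum_k\int\chi H^2du$, equation (2.2) yields $P'\ge-CP-Ch\sqrt P$. Gronwall's lemma, applied backwards from $t_0$, gives $\sqrt{P(t)}\le C\int_t^{t_0}h$. Since $h\in L^2$,
$$W_t(y_2)\le C(t_0-t). \tag{6.1}$$

Let $D(t)=\int(\partial_u\rho^1)^2du$. When $D(t)$ is finite, $\rho^1$ vanishes at the right end of the north pole. It then stays below $1/2$ on the next interval of length $l=\min\{1/(4D(t)),\,y_3-y_2\}$. Along this interval the curve remains above $y_2$ and advances horizontally by at least $l/2$. Thus $W_t(y_2)\ge l/2$.

By (6.1), $D(t)\ge1/(C(t_0-t))$ for almost every $t<t_0$ close to $t_0$. This contradicts (3.6). ∎

### 6.2 Comparison of mobilities

*Proof of Lemma 5.3.* We may assume $\mathcal E<\infty$.

**Away from the poles.** Let $J'$ be the whole interval $J$ in a diagonal chart, or a component of $J\setminus Z(2)$ in a polar chart. Put $Y=\int_{J'}(m+\bar m^s+|\vartheta|)q^2$. By (5.3),
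$$Y\le2\int mq^2+3\int_{J'}|\vartheta|q^2\le2\int mq^2+3c\,\sup_{J'}|\vartheta|q .$$
The function $q$ vanishes at one end of $J'$. By (5.5), Lemma 5.1 and the Cauchy–Schwarz inequality,
$$\sup_{J'}|\vartheta|q\le\int|\vartheta|\,|Dq|+\int_{J'}q\,|\partial\vartheta|\le\int|\vartheta|\,|Dq|+C\sqrt{Y\mathcal E}.$$
Young's inequality gives the claim on $J'$.

**Near a pole.** On $Z(2)$, the integral $\int(\partial\theta)^2/m$ may diverge. We use instead that $\psi=1$ there, so that $q=(\lambda w-M)_+$.

By (5.5), we can cut $Z(2)$ into intervals $L$ of a common length $l\ge1/(C\mathcal E)$, on each of which $m\wedge\frac34$ and $\bar m^s\wedge\frac34$ vary by at most $1/8$. Put $c_L=\int_Lq$ and $\mathcal D_L=\int_L|\vartheta|\,|Dq|$, with $L$ open. Since $\sum_Lc_L\le c$, it suffices to prove
$$\int_L(\bar m^s+|\vartheta|)q^2\le C\Big(\int_Lmq^2+c_L\mathcal D_L+\frac{c_L^2}l\Big). \tag{6.2}$$
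At least one of the following three cases occurs.

*Case 1: $m\ge1/8$ on $L$.* Then $\bar m^s+|\vartheta|\le16m$, and (6.2) follows.

*Case 2: $m\le1/4$ and $\bar m^s\ge1/2$ on $L$.* Then $|\vartheta|\ge1/8$, so
$$\int_Lq^2\le c_L\sup_Lq\le c_L\big(c_L/l+8\mathcal D_L\big).$$

*Case 3: $m\le1/4$ and $\bar m^s\le5/8$ on $L$.* Both slopes are bounded. Hence $q$ is Lipschitz, and $2\lambda|\vartheta|\le|\partial q|\le C\lambda|\vartheta|$ on $\{q>0\}$. Let $\tilde q=q-\inf_Lq$ and $B=\int_L|\partial\tilde q|\,\tilde q^2$. As $\inf_L\tilde q=0$, we have $\sup_L\tilde q^3\le3B$. Therefore
$$B^2\le\int_L(\partial q)^2\int_L\tilde q^4\le3Bc_L\int_L(\partial q)^2\le CBc_L\lambda\mathcal D_L .$$
It follows that
$$\int_L|\vartheta|q^2\le2\int_L|\vartheta|\tilde q^2+2l\big(\inf_Lq\big)^2\le\frac B\lambda+\frac{2c_L^2}l\le Cc_L\mathcal D_L+\frac{2c_L^2}l .$$
Together with $\bar m^s\le m+2|\vartheta|$, this proves (6.2). ∎

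## Appendix A. Replacement lemma and energy estimate

### A.1 Proof of Lemma 3.2

We use a discrete Tanaka formula for a quadratic observable. Related martingales appear in the study of equilibrium fluctuations in [GJ].

Let $h$ be smooth on $[0,\infty)$ and zero on $[1,\infty)$, with $h'(0)=-1$. Then $\int_0^\infty h''=1$. For a smooth compactly supported $\varphi(t,u)$ and $\varepsilon=1/n$, set
$$K_{ij}=\varepsilon\,\varphi\Big(t,\frac{i+j}{2N}\Big)h\Big(\frac{j-i}{\varepsilon N}\Big),\qquad\Phi=\frac1{N^2}\sum_{i<j}K_{ij}\,\xi_i\xi_j .$$
Both $\Phi$ and $\partial_t\Phi$ are $O(\varepsilon^2)$. A flip changes $\Phi$ by $O(\varepsilon/N^2)$, and a deletion changes it by $O(\varepsilon^2/N)$. In (3.5), the deletions therefore contribute $O(\varepsilon^2)$. The terms containing $r_b-1$ contribute at most $C\varepsilon|F^N|$, which is $O(\varepsilon)$ by (3.3). Thus
$$\limsup_N\Big|\int_0^{\tau_N}\frac{N^2}2\sum_b\Delta_b\Phi\,dt\Big|\le C\varepsilon .$$

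The integrand is the exclusion generator applied to $\Phi$. It is obtained by letting the two-particle exclusion generator act on $K$. For $j>i+1$, this turns $K_{ij}$ into
$$\varepsilon^{-1}\varphi h''+\tfrac\varepsilon4h\,\partial_u^2\varphi+O_\varepsilon(1/N).$$
For $j=i+1$, it gives
$$\tfrac{N^2}2\big(K_{i-1,j}+K_{i,j+1}-2K_{ij}\big)=-N\varphi+O_\varepsilon(1).$$
Let $\varrho$ be a weak-$*$ limit point of the products in the lemma. Since $\xi_t$ converges weakly to $\rho_t$ for each $t$,
$$\Big|\int_0^\tau\!\!\int\varphi\varrho\,du\,dt-\int_0^\tau\!\!\int\!\!\int_0^1\varphi\big(t,u+\tfrac{\varepsilon r}2\big)\rho_t(u)\rho_t(u+\varepsilon r)h''(r)\,dr\,du\,dt\Big|\le C\varepsilon .$$
Letting $\varepsilon\to0$ shows that $\varrho=\rho^2$ before time $\tau$. ∎

### A.2 Proof of Lemma 3.3

This is the usual entropy computation (see for instance [FLM]), with a source term added. Let the subscript $n$ denote mollification in space and time, and put $\mathsf j=\chi(\rho)H$. The Cauchy–Schwarz inequality and the concavity of $\chi$ give
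$$\mathsf j_n^2\le\chi(\rho_n)\,(\chi(\rho)H^2)_n .$$
Define $S$ by $S''=1/(\chi+\varepsilon)$ and $S(\frac12)=S'(\frac12)=0$. Then $0\le S\le\log2$, $\sqrt\chi\,|S'|\le C$ and $|S'|\le1/\varepsilon$.

Let $\zeta\in C_c^\infty(J,[0,1])$ equal $1$ on $J'$. With $S$ and its derivatives evaluated at $\rho_n$,
$$\frac d{dt}\int\zeta S+\frac12\int\zeta S''(\partial_u\rho_n)^2=\frac12\int\zeta''S+\int\zeta S''\,\mathsf j_n\,\partial_u\rho_n+\int\zeta'S'\,\mathsf j_n+\int\zeta S'\nu_n .$$
The second term on the right is at most $\frac14\int\zeta S''(\partial_u\rho_n)^2+\int\zeta(\chi H^2)_n$. The third is at most $C+C\int_{{\rm supp}\,\zeta}(\chi H^2)_n$. Integrate over a compact subinterval of $(0,t)$, let $n\to\infty$ using weak lower semicontinuity, and exhaust $(0,t)$. ∎

## Appendix B. Topological facts

Every $\Gamma\in\Omega$ satisfies
$$\Gamma=\bigcap_k\Gamma^{(k)}. \tag{B.1}$$
Indeed, if $X\notin\Gamma$, then $\Gamma$ misses a horizontal and a vertical half-line issued from $X$. By connectedness, it misses either the closed quadrant they bound or the opposite one. So $X\notin\Gamma^{(k)}$ for some $k$.

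The set $\Omega$ is closed for $d_{\mathcal H}$, and its bounded closed subsets are compact [D, Proposition B.1]. (The requirement there that droplets contain the origin is removed by translation.) Each $X^k$ is a Lipschitz function of $\Gamma$ in the supremum norm. By (B.1), the map $\Gamma\mapsto(X^k)_k$ is injective, so it is a homeomorphism on compact sets. It also follows that Hausdorff convergence in $\Omega$ implies convergence in volume.

If $\Gamma_n\to\Gamma$, limit points of a pole or region of $\Gamma_n$ lie in the corresponding pole or region of $\Gamma$. Hence both conditions of Definition 2.1 are open. Moreover, on a compact subset of $\mathcal U$, opposite regions are uniformly separated, and consecutive poles are uniformly separated in both coordinates.

It remains to check (5.1). By Definition 2.1 and the choice of $\delta$, the arc of $\Gamma^*$ in the north chart misses regions 2 and 3. The arc in the first diagonal chart misses regions 2, 3 and 4. This gives the functions $\omega_j$. With (B.1), it also shows that for small $\eta$, a point above the graph of $g_j'$ and below that of $g_j$ lies in $\Gamma\setminus\Gamma'$. The charts preserve area, so the first inequality follows.

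Conversely, a point of $\Gamma\setminus\Gamma'$ lies in $\Gamma^{(k)}\setminus\Gamma'^{(k)}$ for some $k$. As $\eta\to0$, such points accumulate only on region $k$ of $\Gamma^*$. That region is covered by the interiors of the cores of its three charts. For small $\eta$, the point therefore lies between the two graphs, above the core of one chart. This gives the second inequality. ∎
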